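\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{fact}[equation]{Fact}
\newtheorem{prop}[equation]{Proposition}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ima}{Im}
\newcommand{\QF}{\mathrm{QF}}
\newcommand{\de}{\mathrm d}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\D}{\mathbb D}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}

\title{The optimal lower bound for the Hodge spectrum\\
of hyperbolic 3-manifolds of large injectivity radius}
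\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

{\small
\textsc{Abstract.---}
Let $\mu_1(M)$ be the first eigenvalue of the Hodge Laplacian on the coexact
1-forms of a closed hyperbolic 3-manifold $M$. We show that
$\mu_1(M)\geq\exp(-(\frac1{3\pi}+o(1))\vol M)$ as the injectivity radius tends
to infinity, and that the constant $\frac1{3\pi}$ is optimal. More generally, we
determine all possible joint exponential rates of the first $k$ eigenvalues, of
the torsion in homology and of the Thurston norm. They fill a simplex, whose only
nontrivial face comes from the Cheeger--M\"uller theorem.

\medskip
Keywords: Hodge Laplacian, small eigenvalues, hyperbolic manifolds, analytic
torsion, Thurston norm.
}

\section{Introduction}

This article determines how small the first eigenvalues of the Hodge Laplacian
can be, in terms of the volume, on a closed hyperbolic 3-manifold of large
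injectivity radius. All manifolds are oriented. In dimension~3, the nonzero
spectrum in every degree is determined by the nonzero eigenvalues
$\lambda_1\leq\lambda_2\leq\dots$ on functions and the eigenvalues
$0<\mu_1\leq\mu_2\leq\dots$ on coexact 1-forms.

We first recall what is known. For functions, R.~Schoen \cite{Sc} proved that
$\lambda_1\geq c/(\vol M)^2$. For 1-forms there is no bound in terms of the
volume alone, because short geodesics create small eigenvalues
(\cite{McG}, \cite{DM}). At bounded volume, P.~Jammes \cite{Ja} obtained a lower
bound for $\mu_1$ that is exponential in the diameter. The exponential factor
comes from the relative position of the cohomologies of the pieces of the
manifold. If instead the injectivity radius is bounded below, comparison with an
integer matrix gives $\mu_1\geq e^{-C\vol M}$ (see \cite{Ma08}, \cite{LiS}). This
is the right order of magnitude:

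\begin{theo}[\cite{Ru}]
There are $c>0$ and closed hyperbolic 3-manifolds $M_n$ with $\inj M_n\geq c$,
$\vol M_n\to\infty$ and $\mu_1(M_n)\leq e^{-c\vol M_n}$.
\end{theo}

The case $\inj M\to\infty$ has a special interest. There, very small eigenvalues
are a main obstacle to the conjecture of N.~Bergeron and A.~Venkatesh \cite{BV}
on the growth of torsion in homology, and this motivates the estimates of
M.~Lipnowski and M.~Stern \cite{LiS}. One might hope that a manifold which looks
like $\Hy^3$ on larger and larger balls has no exponentially small eigenvalue.
Our first result shows that this is false and gives the exact rate.

\begin{theo}\label{th1}
Let $\eps>0$.
\begin{enumerate}
\item There is $R>0$ such that every closed hyperbolic 3-manifold with
$\inj M\geq R$ satisfies
$$\mu_1(M)\geq\exp\Bigl(-\Bigl(\frac1{3\pi}+\eps\Bigr)\vol M\Bigr).$$
\item For every $R>0$ and every sufficiently large $V$, there is a closed
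hyperbolic 3-manifold with $\inj M\geq R$, $\vol M\leq V$ and
$$\mu_1(M)\leq\exp\Bigl(-\Bigl(\frac1{3\pi}-\eps\Bigr)V\Bigr).$$
\end{enumerate}
\end{theo}

The second result treats several eigenvalues together with two topological
invariants. Let $\Tor M$ be the torsion subgroup of $H_1(M;\Z)$. Let $\kappa(M)$
be the least number $\kappa\geq1$ such that $H^1(M;\Q)$ is spanned by integral
classes of Thurston norm at most $\kappa$. Bergeron, \c Seng\"un and Venkatesh
\cite{BSV} conjecture that $\kappa$ is polynomial in the volume for congruence
covers of an arithmetic manifold. J.~Brock and N.~Dunfield \cite{BD17} showed
that it can be exponential when the injectivity radius is only bounded below.

\begin{theo}\label{th2}
Let $a_1\geq\dots\geq a_k\geq0$ and $t,r\geq0$. There is a sequence of closed
hyperbolic 3-manifolds with $\inj M_n\to\infty$ and
$$\frac{-\log\mu_i(M_n)}{\vol M_n}\to a_i,\qquad
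\frac{\log|\Tor M_n|}{\vol M_n}\to t,\qquad
\frac{\log\kappa(M_n)}{\vol M_n}\to r$$
if and only if
\begin{equation}\label{simplex}
\tfrac12(a_1+\dots+a_k)+t+2r\leq\frac1{6\pi}.
\end{equation}
In that case one can also require that $\Tor M_n$ have a cyclic subgroup of
index $e^{o(\vol M_n)}$.
\end{theo}

In particular the optimal rate is $\frac1{12\pi}$ for $\kappa$, and
$\frac1{6\pi}$ for the order of a single homology class. We do not claim that our
examples are arithmetic, or that they cover a common manifold. They show that
local convergence to $\Hy^3$ imposes no constraint on these rates
beyond~\eqref{simplex}.

The necessity of \eqref{simplex} follows from the Cheeger--M\"uller theorem along
familiar lines (\cite{BV}, \cite{BD15}). For covers of a fixed manifold, the
bound $t\leq\frac1{6\pi}$ is due to T.~L\^e \cite{Le}. The substance of the
article is the converse. The Cheeger--M\"uller formula involves only the product
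of all the small eigenvalues, and we must concentrate this product in a single
one without wasting a positive proportion of the volume. There are three steps.

First, we find a fibered manifold whose infinite cyclic cover has large
injectivity radius and whose monodromy expands homology at nearly the rate
$\vol/6\pi$. This uses the harmonicity behind the Kontsevich--Forni formula
(\cite{KZ}, \cite{Fo}; compare \cite{AB}). Long product regions also drive the
examples of \cite{BD17} and \cite{Ru}, but here the expansion is shared among
many directions in homology. Second, we show that systems of linear equations can
be realized in the cohomology of a manifold glued from such regions and from a
fixed finite set of other pieces. Third, we write a system which accumulates all
the expanding directions in one integer. It combines Horner's rule with a table
of multiples, as in A.~Brauer's addition chains \cite{Bra}.

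Section~\ref{rec} collects the facts on hyperbolic manifolds that we use, and
Section~\ref{low} proves the lower bound. Sections~\ref{fib}, \ref{glu}
and~\ref{lin} carry out the three steps. The theorems are proved in
Section~\ref{fin}.

\section{Geometry and finite covers of hyperbolic manifolds}\label{rec}

\subsection{Hyperbolic and almost hyperbolic manifolds}

The systole $\sys N$ of a complete hyperbolic manifold is the infimum of the
translation lengths of the nontrivial elements of $\pi_1N$. For a closed surface
$F$, let $\QF_R(F)$ be the open set of marked quasi-Fuchsian manifolds
$Q\cong F\times\R$ with $\sys Q>R$. We write $Q(Y,Y')$ for the quasi-Fuchsian
manifold with conformal boundary $Y,Y'$. The following fact is standard.

\begin{fact}\label{broken}
For every $\theta>0$ there are $L,c>0$ with the following property. Consider a
broken geodesic in hyperbolic space whose angles are at least $\theta$ and whose
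segments, other than the first and the last, have length at least $L$. Then it
is injective, and it is a $(2,c)$-quasi-geodesic.
\end{fact}

\begin{theo}[\cite{Bro}]\label{brooks}
A convex cocompact Kleinian group has arbitrarily small quasiconformal
deformations that are contained in cocompact discrete groups of isometries of
$\Hy^3$.
\end{theo}

The next statement, which extends unpublished work of G.~Tian, is the case $n=3$,
$\delta=1$ of Theorem~1 of U.~Hamenst\"adt and F.~J\"ackel.

\begin{theo}[\cite{HJ}]\label{hj}
For every $K>1$ there is $\eta>0$ with the following property. Let $(M,g)$ be a
closed 3-manifold with $\inj\geq1$, $|\sec+1|\leq\eta$, $|\nabla\Ric|\leq1$ and
$$\int_Me^{-d(x,y)}\,|\Ric+2g|^2(y)\,\de y\leq\eta\quad\text{for all }x\in M.$$
Then $g$ is $K$-bilipschitz to a hyperbolic metric.
\end{theo}

We also use the comparison of the Thurston and harmonic norms on $H^1(M;\R)$, for
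$M$ closed and hyperbolic \cite{BD17}:
\begin{equation}\label{norms}
\frac\pi{\sqrt{\vol M}}\|\cdot\|_{Th}\leq\|\cdot\|_{L^2}
\leq\frac{10\pi}{\sqrt{\inj M}}\|\cdot\|_{Th}.
\end{equation}

\begin{lem}\label{short}
Let $\mathcal K$ be a compact subset of the moduli space of a closed surface $F$,
and let $R>0$. Consider the manifolds $Q(Y,Y')$ for which the Teichm\"uller
segment $[Y,Y']$ projects into $\mathcal K$. The elements of $\pi_1F$ having
length at most $R$ in one of them lie in finitely many orbits of
$\mathrm{Aut}(\pi_1F)$.
\end{lem}

\begin{proof}
These manifolds have a common positive lower bound on the injectivity radius
(\cite{Mi01}, \cite[Theorems 1.5 and 1.6]{Ra}). Hence each point of the convex
core is at bounded distance from a pleated surface \cite{Ca}, and the lifts of
pleated surfaces to $\Hy^3$ are uniformly proper \cite{Mi93}. An element of
length at most $R$ therefore has bounded length on a pleated surface. The
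injectivity radius of that surface is bounded below, and Mumford's compactness
theorem concludes.
\end{proof}

\subsection{A separability lemma}

\begin{lem}\label{sep}
Let $G$ be a cocompact discrete group of isometries of $\Hy^n$, $n=2$ or $3$. Let
$\Lambda\subset G$ be an orientation-preserving convex cocompact subgroup which
is free or a closed surface group, with $\sys(\Hy^n/\Lambda)>R$. Let
$Z\subset\Hy^n/\Lambda$ be compact. Then $\Hy^n/\Lambda$ covers a closed oriented
manifold $W$, itself a finite cover of $\Hy^n/G$, such that $Z$ embeds in $W$,
$\sys W>R$, and $H^1(W;\Q)\to H^1(\Lambda;\Q)$ is onto.
\end{lem}

\begin{proof}
Each required property of a finite index subgroup containing $\Lambda$ passes to
smaller such subgroups, so we arrange them one at a time. Quasiconvex subgroups
of $G$ are separable (\cite{Sco}, \cite{Ag}, \cite{HW}), and this gives the
embedding of $Z$. It also shows that the closure of $\Lambda$ in the profinite
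completion of $G$ is the profinite completion of $\Lambda$, which is
torsion-free. By compactness, some finite index subgroup containing $\Lambda$
avoids the finitely many conjugacy classes of nontrivial torsion elements. So we
may assume that $\Hy^n/G$ is an oriented manifold.

By \cite{BB}, an element of $G$ which is not conjugate into $\Lambda$ is not
conjugate into the image of $\Lambda$ in some finite quotient. Applying this to
the finitely many nontrivial conjugacy classes of length at most $R$ gives
$\sys W>R$.

Finally, there is a finite index normal subgroup $G_0\subset G$ such that
$\Lambda_0=\Lambda\cap G_0$ is a retract of a finite index subgroup
$G_1\subset G_0$ (\cite{Ag}, \cite{HW}). After intersecting $G_1$ with its
conjugates under $\Lambda$, we may assume that $\Lambda$ normalizes it. The map
$H^1(G_1;\Q)\to H^1(\Lambda_0;\Q)$ is onto and equivariant under the finite group
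$\Lambda/\Lambda_0$. Taking invariants, we see that
$H^1(G_1\Lambda;\Q)\to H^1(\Lambda;\Q)$ is onto.
\end{proof}

\section{Lower bound for the spectrum}\label{low}

\begin{prop}\label{budget}
For fixed $k$, as $\inj M\to\infty$,
$$\frac12\sum_{i=1}^k\log\frac1{\mu_i(M)}+\log|\Tor M|+2\log\kappa(M)
\leq\Bigl(\frac1{6\pi}+o(1)\Bigr)\vol M.$$
\end{prop}

\begin{proof}
Write $V=\vol M$ and $b=b_1(M)$, and let $\Reg$ be the covolume of $H^1(M;\Z)$ in
the harmonic norm. Put
$$\Theta(t)=\frac12\sum_ie^{-t\mu_i}-\sum_ie^{-t\lambda_i}
=\frac12\Tr e^{-t\Delta_1}-\frac32\Tr e^{-t\Delta_0}+\frac{3-b}2 .$$
The Cheeger--M\"uller theorem (\cite{Ch}, \cite{Mu}; see \cite{BD15}) says that,
for any $T\geq1$,
\begin{equation}\label{cm}
\log\frac{|\Tor M|\Reg^2}V=\tau_T-\int_T^\infty\Theta(t)\frac{\de t}t,\qquad
\tau_T=-\frac{\de}{\de s}\Big|_{s=0}\frac1{\Gamma(s)}\int_0^Tt^{s-1}\Theta(t)\,\de t.
\end{equation}
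As $\inj M\to\infty$, the heat traces divided by $V$ converge to the local heat
traces of $\Hy^3$, with an error $o(1)e^{-1/t}$ on $(0,T]$, and $b=o(V)$. So
$\tau_T/V$ converges to the corresponding quantity $\tau^{(2)}_T$ of $\Hy^3$.
Moreover $\tau_T^{(2)}\to\frac1{6\pi}$ as $T\to\infty$. For these facts see
\cite[\S\S3--5]{BV} and \cite{LuS}.

We next estimate the integral in \eqref{cm}. Take a maximal
$\frac1{10}$-separated subset of $M$, and join by an edge its points at distance
at most $\frac12$. This graph has bounded degree, it has $E\asymp V$ edges, and
it carries $H_1(M)$. For each $L$, a spanning tree can be cut into at most
$\max(1,CV/L)$ subtrees with at most $CL$ vertices, and each of these has
spectral gap at least $c/L^2$. The $i$-th nonzero eigenvalue of the graph is thus
at least $c(i/V)^2$. By discretization \cite{Ma05} the same bound holds for
$\lambda_i$, when $i$ is less than the number of vertices. Since
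$\Tr e^{-\Delta_0}\leq CV$, we get $\sum e^{-t\lambda_i}\leq CV/\sqrt t$ for
$t\geq1$. On the other hand
$\int_T^\infty e^{-t\mu}\,\de t/t\geq\log\frac1{T\mu}-1$. We keep only the first
$k$ coexact eigenvalues in \eqref{cm}, let $\inj M\to\infty$, and then let
$T\to\infty$. This gives the proposition with $\Reg$ in place of $\kappa$.

It remains to show that $\kappa\leq e^{o(V)}\Reg$, and we may assume $b\geq1$. By
elliptic estimates, integration along edges is a map of norm at most $C$ from
harmonic 1-forms to $\R^E$. The matrix of the fundamental cycles of a spanning
tree is totally unimodular. Hence any $b-1$ of these cycles span in $H_1(M;\R)$,
with the dual norm, a volume at most $C^{b}\binom E{b-1}^{1/2}=e^{o(V)}$. A
nonzero vector $y$ of the lattice $H_1(M;\Z)/\Tor M$ can be completed to a
rational basis by such cycles, so $\Reg^{-1}\leq\|y\|e^{o(V)}$. By the
transference theorem \cite{Ba}, $H^1(M;\Z)$ then contains $b$ independent vectors
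of harmonic norm at most $b\,e^{o(V)}\Reg$. We conclude with \eqref{norms}.
\end{proof}

\section{Homology and volume of fibered manifolds}\label{fib}

The Mahler measure $\m(A)$ of a matrix is the product of $\max(1,|\lambda|)$ over
its eigenvalues. We write $M_\varphi$ for the mapping torus of $\varphi$.

\begin{prop}\label{fiber}
Let $R'>0$ and $0<\eps<1$. There are a closed surface $S$, a pseudo-Anosov map
$\varphi$ of $S$ and a path $(Q_s)_{s\geq0}$ in $\QF_{R'}(S)$ such that:
\begin{enumerate}
\item $Q_0$ is Fuchsian, and $Q_s$ converges strongly to the infinite cyclic
cover of $M_\varphi$ as $s\to\infty$ through the integers;
\item the action $A$ of $\varphi$ on $H^1(S)$ satisfies
$\log\m(A)\geq(1-\eps)\vol(M_\varphi)/6\pi$.
\end{enumerate}
\end{prop}

Let $S_0$ be the surface of genus 2. Choose a Teichm\"uller disc $\D$ whose
stabilizer $\Gamma$ in the mapping class group acts on it as a lattice
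\cite{Ve}. Give $\D$ the metric of curvature $-1$ and fix $o\in\D$. Let
$S_j\to S_0$ be a tower of characteristic covers with $\bigcap\pi_1S_j=\{1\}$, of
degree $d_j$ and genus $g_j=d_j+1$. Every $f\in\Gamma$ lifts to $S_j$. We choose
a lift and write $f_*$ for its action on $H_1(S_j;\R)$.

A point $z\in\D$ gives $S_j$ a period matrix $\Omega(z)$, holomorphic in $z$, and
a Hodge norm $\|\cdot\|_z$ on $H_1(S_j;\R)$ and its exterior powers. We have
$\|f_*w\|_{fz}=\|w\|_z$. Let $e^{\pm s_1},\dots,e^{\pm s_{g_j}}$ be the singular
values of $\|\cdot\|_z$ relative to $\|\cdot\|_o$, and put
$$u_j(z)=\frac1{d_j}\sum_i\log\cosh s_i .$$
We call $w\in\Lambda^{g_j}H_1(S_j;\R)$ \emph{Lagrangian} if it is the wedge of a
basis of a Lagrangian subspace. If this basis has matrix $\binom{P_1}{P_2}$, then
\begin{equation}\label{siegel}
\|w\|_z=\frac{|\det(P_1+\Omega(z)P_2)|}{\sqrt{\det\Ima\Omega(z)}},\qquad
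\prod_i\cosh s_i=\frac{|\det(\Omega(z)-\overline{\Omega(o)})|}
{2^{g_j}\sqrt{\det\Ima\Omega(z)\det\Ima\Omega(o)}} .
\end{equation}
Both determinants in the numerators are holomorphic and never vanish. Therefore
\begin{equation}\label{harm}
z\mapsto d_j^{-1}\log\|w\|_z-u_j(z)\quad\text{is harmonic on }\D.
\end{equation}
Two points of $\D$ at distance $\delta$ differ by an $e^\delta$-quasiconformal
map, which distorts the Hodge norm by at most $e^{\delta/2}$. So both terms in
\eqref{harm} are 1-Lipschitz. After passing to a subsequence, $u_j$ converges
locally uniformly to a function $u\geq0$ with $u(o)=0$.

\begin{lem}\label{volu}
There is $C_0$ such that, whenever $f_1,\dots,f_n\in\Gamma$ and $f=f_1\cdots f_n$
is pseudo-Anosov,
$$\frac{\vol M_f}{6\pi}\leq\sum_{i=1}^n\bigl(u(f_io)+C_0\bigr).$$
\end{lem}

\begin{proof}
Fix a cell structure on $S_0$. The $\ell^2$ chain complex of the universal cover
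has differentials with closed range, and its homology is concentrated in
degree~1. The mapping torus formula for $L^2$-torsion
\cite[Theorem 3.106]{Lu} and the theorem of L\"uck and Schick \cite{LuS} give
$\vol(M_f)/6\pi=\log\det(1-B)$. Here $\det$ is the Fuglede--Kadison determinant
over $\pi_1M_f$, and $B$ is induced by the action of $f$ on the first
$\ell^2$-homology. Since $(1-B)^*(1-B)\leq2+2B^*B$,
$$\vol(M_f)/6\pi\leq\tfrac12\operatorname{tr}\log(2+2B^*B).$$

The operator $B^*B$ is induced from $\Pi f_\#^*\Pi f_\#\Pi$, where $f_\#$ is the
chain map and $\Pi$ is the projection onto harmonic 1-chains. The same expression
makes sense on $S_j$, with norm bounded independently of $j$. By L\"uck's
approximation theorem \cite{Lu}, the projections $\Pi$ can be approximated in the
normalized Hilbert--Schmidt norm by polynomials in the cellular Laplacian,
uniformly for large $j$. So the normalized moments converge, and the right-hand
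side above equals $\lim_j\frac1{2d_j}\sum\log(2+2\sigma^2)$, where $\sigma$ runs
over the singular values of $f_*$ for the cellular norm on $H_1(S_j;\R)$.

The cellular norm and $\|\cdot\|_o$ are comparable uniformly in $j$. Hence
$\vol(M_f)/6\pi\leq u(fo)+C$, with $C$ independent of $f$. Finally, $u_j(fo)$
differs from $d_j^{-1}\log\|\Lambda^{g_j}f_*\|_o$ by at most $2\log2$, and the
operator norm is submultiplicative.
\end{proof}

\begin{lem}\label{linear}
There is $c>0$ such that, for all large $T$, the mean of $u$ on the circle of
radius $T$ about $o$ is at least $cT$.
\end{lem}

\begin{proof}
By \eqref{siegel}, $u_j$ has the same Laplacian as
$-\frac1{2d_j}\log\det\Ima\Omega$. This Laplacian is nonnegative and
$\Gamma$-invariant. So $u$ is subharmonic, with a $\Gamma$-invariant Riesz
measure $\nu$. If $\nu=0$, the minimum principle gives $u=0$. This contradicts
Lemma~\ref{volu}, applied with $n=1$ to high powers of a pseudo-Anosov element.
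As $\Gamma$ is a lattice, it follows that $\nu(B(o,T))\geq c'e^T$ for large $T$.
By Jensen's formula, the derivative of the mean is $\nu(B(o,T))/(2\pi\sinh T)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{fiber}]
\emph{A finite set of mapping classes.} Choose concentric open arcs
$U\Subset U'\Subset U''$ of directions at $o$, such that $U''$ has normalized
measure less than $\eps c/8$. For constants $C$ and $T$, let $\mathcal F$ be the
finite set of those $f\in\Gamma$ for which $|d(o,fo)-T|\leq C$, the direction of
$f^{-1}o$ lies in $U$, and the direction of $fo$ lies outside $U'$.

We claim that $C$ can be chosen so that, for all large $T$, a proportion at least
$1-\eps c/4$ of the circle of radius $T$ lies within $C$ of $\mathcal Fo$. Large
circles equidistribute in $\D/\Gamma$ \cite{EM}. So this proportion of their
points have direction outside $U''$ and lie at bounded distance from an orbit
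point $f'o$. Finitely many translates of $U$ cover $\partial\D$. Hence there is
$f''$ in a fixed finite subset of $\Gamma$ such that $(f'f'')^{-1}o$ has
direction in $U$. Then $f'f''\in\mathcal F$, which proves the claim.

Fix $T$ large, with in particular $\eps cT/2-2C\geq C_0+1$. For
$f_i\in\mathcal F$, the broken geodesic through $o,f_1o,f_1f_2o,\dots$ has long
segments, and its angles are bounded below in terms of $U$ and $U'$. By
Fact~\ref{broken}, every nonempty product of elements of $\mathcal F$ is
pseudo-Anosov, and its axis lies within a fixed distance of $\Gamma o$. These
axes are Teichm\"uller geodesics that project into one compact subset of moduli
space. By Lemma~\ref{short}, and because the covers are characteristic, we can
fix $j$ so large that $Q(Y,Y')$ lifts to an element of $\QF_{R'}(S_j)$ whenever
$Y,Y'$ lie on such an axis. We also require $|u_j-u|\leq1$ on the circle of
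radius $T$. Put $S=S_j$, $d=d_j$ and $g=g_j$.

\emph{Choice of the monodromy.} For a Lagrangian $w$, let
$$\Phi(z)=\frac1d\log\frac{\|w\|_z}{\|w\|_o}-(1-\eps)u(z).$$
On the circle of radius $T$ we have $\Phi\leq T$. By \eqref{harm} and
Lemma~\ref{linear}, the mean of $\Phi$ there is at least $\eps cT-1$. So
$\Phi\geq\eps cT/2$ at some point within $C$ of $\mathcal Fo$. As $\Phi$ is
2-Lipschitz, $\Phi(fo)\geq C_0+1$ for some $f\in\mathcal F$. Define
$$B_f=e^{-(1-\eps)d(u(fo)+C_0)}\,\Lambda^gf_*^{-1},\qquad f\in\mathcal F.$$
We have shown that for every Lagrangian $w$ there is $f$ with
$\|B_fw\|_o\geq e\|w\|_o$. The vector $B_fw$ is again Lagrangian, so the joint
spectral radius of the $B_f$ exceeds~1. By the Berger--Wang theorem \cite{BW},
the joint spectral radius of a finite set of matrices is the supremum of the
$n$-th roots of the spectral radii of products of length $n$. So some product
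$B_{f_n}\cdots B_{f_1}$ has spectral radius greater than~1.

Let $f=f_1\cdots f_n$, and let $\varphi$ be the product of the chosen lifts. The
spectral radius of $\Lambda^g\varphi_*^{-1}$ is $\m(A)$. By Lemma~\ref{volu},
$$\log\m(A)\geq(1-\eps)\,d\sum_i\bigl(u(f_io)+C_0\bigr)
\geq(1-\eps)\frac{\vol M_\varphi}{6\pi}.$$
Parametrize the axis of $f$ so that $Y_{s+1}=fY_s$, and let $Q_s$ be the lift of
$Q(Y_{-s},Y_s)$. The strong convergence is Thurston's construction of the
hyperbolic structure on $M_f$ (see \cite[Chapter~3]{McM}).
\end{proof}

\section{Gluing with large injectivity radius}\label{glu}

Fix $R\geq4$ and $0<\eps<1$, and take $R'$ sufficiently large in terms of $R$.
Let $S,\varphi,Q_s,A$ be given by Proposition~\ref{fiber}, and let $X$ be the
totally geodesic surface in $Q_0$. We write $v=\vol M_\varphi$, $H=H^1(S;\Q)$ and
$H_\Z=H^1(S;\Z)$, and we denote the cup product by $\omega$.

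\subsection{Blocks and wires}

Let $Q$ be a hyperbolic manifold marked by $F\times\R$. A \emph{neck} of $Q$ is
the image of $F\times[-1,1]$ under a diffeomorphism isotopic to the marking, with
the induced metric, such that every path crossing it has length greater than $R$.

A \emph{block} is a compact connected Riemannian 3-manifold in which all loops of
length at most $R$ are contractible, and whose boundary components have disjoint
collars isometric to necks. A collar is an \emph{input} if the boundary is
$F\times\{-1\}$, and an \emph{output} if it is $F\times\{1\}$. The \emph{defect}
of a block is the largest of the three numbers
$$\sup|\sec+1|,\qquad\sup|\nabla\Ric|,\qquad\int|\Ric+2g|^2 .$$
We glue blocks by identifying a whole output neck with an isometric input neck.
A loop of length at most $R$ cannot cross a neck, so the result is again a block.

\begin{lem}\label{wire}
Let $\eta>0$, and take necks in two manifolds belonging to the same component of
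$\QF_R(F)$. There is a block of defect at most $\eta$ with these necks as its
only input and output, such that each class in $H^1(F;\Q)$ is the restriction to
both necks of one class on the block.
\end{lem}

We call such a block a \emph{wire}.

\begin{proof}
Suppose first that both necks lie in the same manifold $Q$, and let $Z$ be a
larger compact product region containing them. By Theorem~\ref{brooks} and
Lemma~\ref{sep}, after an arbitrarily $C^3$-small change of its metric, $Z$
embeds isometrically and incompressibly in a closed hyperbolic manifold $W$ such
that $\sys W>R$ and $H^1(W;\Q)\to H^1(F;\Q)$ is onto. Since the cup product of
$F$ is nonzero, $F$ does not separate $W$. In the infinite cyclic cover dual to
$F$, take the region going from the first neck, in one lift of $Z$, to the second
neck, in the next lift. It is a hyperbolic block with the required cohomological
property. Near its ends, its metric is as close as we wish to that of $Q$.

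In general, join the two manifolds by a smooth path $(Q^t)_{0\leq t\leq1}$ in
$\QF_R(F)$, and choose a smooth family of necks in the $Q^t$. For $0\leq i\leq N$
make the above construction in $Q^{i/N}$. Use the chosen neck at both ends,
except that the first input and the last output are the given necks. By cutting
off in fixed neighbourhoods of the necks, change the metrics so that consecutive
necks are isometric and the two extreme necks are exactly the given ones. The
changes are $O(1/N)$ in $C^3$. For large $N$ we still have blocks, because the
systole along the path is bounded away from $R$. Each block has pointwise errors
$O(1/N)$ and contributes $O(1/N^2)$ to the integral. Their union has defect
$O(1/N)$.
\end{proof}

\subsection{Gates}

The \emph{standard neck} is the $R$-neighbourhood of $X$ in $Q_0$. Let $\theta$
be a linear automorphism of $H^p$. A \emph{gate} for $\theta$ is a block with $p$
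standard inputs and $p$ standard outputs, such that for every $w\in H^p$ some
rational cohomology class restricts to $w$ on the inputs and to $\theta w$ on the
outputs. The standard neck is invariant under reflection in $X$, so the mirror
image of a gate for $\theta$ is a gate for $\theta^{-1}$.

Choose a finite set $\mathcal C$ of oriented, nonseparating, isometrically
embedded closed geodesics of $X$ which generate $H_1(S;\Z)$. This is possible
because a closed curve that is not isometrically embedded is homologous to a sum
of two shorter ones. An essential arc with endpoints on $c\in\mathcal C$ can be
closed up along $c$ into an essential loop at most twice as long. So distinct
lifts of $c$ to $\Hy^2$ are at distance at least $R'/2$.

We identify curves with their Poincar\'e duals in $H_\Z$. Fix $b\in\mathcal C$,
and $a\in H_\Z$ with $\omega(a,b)=1$. For $c$ in $H$ or in $H^2=H\oplus H$, let
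$\tau_c(w)=w+\omega(w,c)c$.

\begin{lem}\label{gates}
For every $\eta>0$ there are a constant $C$ and gates of defect at most $\eta$
for the following maps:
\begin{enumerate}
\item $A^{\pm n}$ for all large $n$, with volume at most $nv+C$;
\item $\tau_c^{\pm1}$ on $H$, for $c\in\mathcal C$;
\item $\tau_{(c,b)}^{\pm1}$ on $H^2$, for $c\in\mathcal C$.
\end{enumerate}
\end{lem}

\begin{proof}
By taking mirror images, it suffices to obtain one sign in each case.

(1) In the infinite cyclic cover of $M_\varphi$, take the region between a neck
and its $n$-th translate. By strong convergence, a small change of the metric
near the ends makes both necks isometric to a neck of $Q_s$, for a large $s$
independent of $n$. Two wires convert them into standard necks.

(2) Twist $X$ along $c$ through a full turn. A closed geodesic either keeps its
length, or crosses $c$ and has length at least $R'/2$. We obtain a path of
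Fuchsian manifolds in $\QF_R(S)$ from $X$ to its image under the Dehn twist. Take
the corresponding wire and change the marking of its output.

(3) \emph{An auxiliary surface.} Take a hyperbolic pair of pants with oriented
boundary $c_P,b_P,e$, where $c_P$ and $b_P$ have the same lengths as $c$ and $b$
and are at distance $R'$ from each other. By the formulas for right-angled
pentagons and hexagons, its closed geodesics are longer than $R'$, and its
essential arcs with endpoints on $c_P\cup b_P$ have length at least $R'$. Apply
Lemma~\ref{sep} to its fundamental group inside that of its double. We get a
closed surface $P$ with $\sys P>R'$, containing the pair of pants together with
three funnels of width $R'$.

The curves $c_P$ and $b_P$ are independent in $H_1(P)$, since they are in the
double. Their lifts to $\Hy^2$ are at mutual distance at least $R'$. A closed
geodesic crossing $e$ must traverse a funnel, so twisting along $e$ keeps the
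systole at least $R'$.

\emph{A Kleinian group.} Glue two copies of $X$ to $P$, identifying $c$ in the
first copy with $c_P$ and $b$ in the second with $b_P$. In the resulting complex
$K$, four sheets meet along each of these two curves. Develop the universal cover
of $K$ in $\Hy^3$, with totally geodesic sheets meeting at right angles in the
cyclic order $X,X,P,P$. We arrange that the right angle between the two sheets of
$X$, or of $P$, always lies on the negative side of that oriented surface.

Geodesics of $K$ develop to broken geodesics with angles at least $\pi/2$ and
inner segments of length at least $R'/2$. By Fact~\ref{broken}, the developing
map is an injective quasi-isometric embedding. So $K$ embeds as a deformation
retract in a convex cocompact manifold $N$ with $\sys N\geq R'/4>R$. A regular
neighbourhood of $K$ is a compact core with incompressible boundary. Among its
boundary components are two copies of $S$ and a copy of $P$. The group of each
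boundary component is obtained from a Fuchsian group by bending through $\pi/2$
along curves whose lifts are $R'/2$ apart. By Fact~\ref{broken} again, unbending
is a path in $\QF_R$. For the three components just named, it ends at $X$, $X$
and $P$.

\emph{The gate.} Truncate the ends of $N$ so as to obtain a block $N_0$, and let
$\overline N_0$ be its mirror image. Attach wires to the copies of $S$, making
standard inputs on $N_0$ and standard outputs on $\overline N_0$. Join every
other boundary component of $N_0$ to its mirror image by a wire. For $P$, include
in the path a full twist along $e$. This wire then acts on cohomology by
$\alpha\mapsto\alpha+\sigma\alpha(e)\,e$, for a fixed sign $\sigma$.

Let $w\in H^2$. Since $c_P$ and $b_P$ are independent, $w$ extends to a class
$\alpha$ on $N_0$. As $e=-c_P-b_P$ in homology,
$\alpha(e)=\pm\omega(w,(c,b))$. There are two properly embedded annuli in $N_0$,
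with boundaries $c-c_P$ and $b-b_P$. The class $\zeta$ dual to their union
restricts to $(c,b)$ on the copies of $S$, to $e$ on $P$, and to zero on the rest
of the boundary. So $\alpha$ on $N_0$ and $\alpha+\sigma\alpha(e)\zeta$ on
$\overline N_0$ extend over all the wires. The output is
$w\pm\omega(w,(c,b))(c,b)$, with a sign independent of $w$.
\end{proof}

\section{Linear systems}\label{lin}

Fix a basis $e_1,\dots,e_h$ of $H_\Z$ and a large integer $n$. We consider
homogeneous linear systems over $\Q$ with two kinds of equations. A \emph{short}
equation has at most three variables and coefficients $\pm1$. A \emph{long}
equation is a vector equation $x'=A^nx$ in $2h$ variables.

\subsection{Realization by hyperbolic manifolds}

\begin{prop}\label{real}
There is a constant $C$, independent of $n$, with the following property. Take a
system of $p$ short and $k$ long equations, let $(x_i)_{i\in I}$ be the variables
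occurring in it, and let $J\subset I$. Then there is a closed connected
hyperbolic 3-manifold $M$ with
$$\inj M\geq R/4,\qquad\vol M\leq(1+\eps)\bigl(2knv+C(p+k)\bigr).$$
It carries 2-forms $\beta_i$, $i\in I$, which are Thom forms of knots, have
disjoint supports and satisfy $\|\beta_i\|_{L^2}\leq C$. It also contains knots
$\gamma_i$ disjoint from these supports. If $x$ is a solution and $\xi\in\Q^I$
satisfies
\begin{equation}\label{dual}
\sum_{i\in I}\xi_iz_i+\sum_{i\in J}x_iz_i=0\quad\text{for every solution }z,
\end{equation}
then there is a 1-form $\alpha$ on $M$ such that
\begin{equation}\label{alpha}
\de\alpha=\sum_i\xi_i\beta_i,\qquad\int_{\gamma_i}\alpha=x_i,\qquad
\int_M\alpha\wedge\beta_i=\pm x_i\quad(i\in I).
\end{equation}
\end{prop}

\begin{proof}
By adding at most $p+k$ equations $x_i+x_j=y$, each with a new variable $y$, we
may assume that the incidence graph of the system is connected.

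\emph{Circuits.} Call each factor of a power of $H$ a \emph{register}. Gluing
outputs to inputs composes the maps of Lemma~\ref{gates}, each acting on one or
two registers. For $c\in H_\Z$ let
$$E_c(u,w)=\bigl(u+\omega(w,b)c,\ w+\omega(u,c)b\bigr).$$
One checks that $E_c=\tau_{(c,b)}\tau_{(c,0)}^{-1}\tau_{(0,b)}^{-1}$ and
$E_{c'}E_c=E_{c+c'}\tau_{(0,b)}^{\omega(c,c')}$. Since $\mathcal C$ generates
$H_\Z$, every $E_c$ is a composition of gates of types (2) and (3).

Give each variable a register, whose value we write $x_ia+y_ib$. Give each
equation an auxiliary register, with value $u$. Applied to such a pair of
registers, $E_c$ adds $x_ic$ to $u$, adds $\omega(u,c)$ to $y_i$, and fixes
$x_i$. For each equation we now define a composition of gates with two
properties. If $x$ satisfies the equation, then $u$ returns to its initial value.
As this initial value varies, the increment of $y$ runs over all the linear forms
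that vanish on the solutions of the equation.

For a short equation $\sum\ell_ix_i=0$, apply $E_{\ell_ia}$ for each of its
variables. This adds $(\sum\ell_ix_i)a$ to $u$ and $\ell_i\,\omega(u,a)$ to
$y_i$, as required.

For a long equation, write $\mathbf x=\sum x_ie_i$ and
$\mathbf x'=\sum x'_ie_i$. First apply $E_{e_1},\dots,E_{e_h}$ with the registers
of $x_1,\dots,x_h$, and then the same maps in reverse order. This sends $u$ to
$u+2\mathbf x$ and adds $2\omega(u+\mathbf x,e_i)$ to $y_i$. Next apply $A^n$ to
the auxiliary register. Then repeat the first operation with $-e_i$ and $x_i'$ in
place of $e_i$ and $x_i$. Finally apply $A^{-n}$. If $\mathbf x'=A^n\mathbf x$,
the auxiliary register returns to $u$, and the increment of $(y,y')$ is the
linear form
$$(\mathbf z,\mathbf z')\mapsto
2\omega(u+\mathbf x,\mathbf z)-2\omega(A^n(u+\mathbf x),\mathbf z').$$
Since $A$ is symplectic, these are exactly the forms vanishing on the graph of
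$A^n$.

\emph{The manifold.} Compose the circuits of all the equations. Add a gate for
$\tau_b$ on the register of each $i\in J$; it adds $x_i$ to $y_i$. Then glue the
last output of every register to its first input. For the register of $x_i$, call
the neck obtained in this way $N_i$. We get a closed connected manifold $M$, made
of $2k$ gates of type (1) and $O(p+k)$ other gates, in which all loops of length
at most $R$ are contractible.

Each gate has at most four necks, and each neck has width greater than $R\geq4$.
So the weighted integral in Theorem~\ref{hj} is at most
$$\eta\sum_{j\geq0}4^je^{-R\max(j-2,0)}\leq30\eta .$$
If $\eta$ is small enough, depending only on $\eps$, the metric is
$(1+\eps)^{1/3}$-bilipschitz to a hyperbolic one. This gives the bounds on the
volume and the injectivity radius.

\emph{The forms.} Represent each $w\in H$ by a closed form $\hat w$ on $S$,
linearly in $w$, so that $\hat b$ is a Thom form of the curve $b$. Let $\chi$ be
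a function on $[-1,1]$ equal to $0$ near $-1$ and to $1$ near $1$. On $N_i$ put
$\beta_i=\de\chi\wedge\hat b$. Let $\gamma_i=b\times\{-1\}$, oriented so that
$\int_{\gamma_i}\hat w=\omega(w,b)$.

The annihilator of the space of solutions is the sum of the annihilators for the
individual equations. By \eqref{dual}, we can therefore choose the values of the
auxiliary registers so that the total increment of $y_i$, including that due to
$\tau_b$, is $-\xi_i$. We obtain classes on all the gates which agree on all the
necks except the $N_i$. At $N_i$, a class $w_i$ with $\omega(w_i,b)=x_i$ arrives
and the class $w_i+\xi_ib$ leaves. Represent these classes by closed forms that
equal the chosen representatives on the necks, and use
$\hat w_i+\xi_i\chi\hat b$ on $N_i$. The resulting form $\alpha$ satisfies
\eqref{alpha}.
\end{proof}

\subsection{An arithmetic lemma}

Putting $k$ long equations in series multiplies a vector only by about the
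$nk$-th power of the spectral radius of $A$. The next lemma replaces the spectral
radius by the Mahler measure. What matters is that $C_1$ does not depend on $n$.

\begin{lem}\label{horner}
There is $C_1$ such that, for every large prime $n$, there is $C_2(n)$ with the
following property. For every $k\geq1$ there are an integer
$m\geq\m(A)^{(1-\eps)nk}$ and a system of $k$ long and at most $C_1k+C_2(n)$
short equations, with two variables $x_-,x_+$, whose space of solutions projects
onto the line $x_+=mx_-$.
\end{lem}

\begin{proof}
Any fixed rational linear relation can be expressed by short equations, using
auxiliary variables. Put $A$ in rational canonical form. At the cost of a bounded
number of short equations, a long equation then gives independent equations
$x'=B^nx$, one for each companion block $B$. We have $\m(A)=\prod\m(B)$. So it
suffices to treat each block with $\m(B)>1$, and then to put the resulting
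systems in series. Let $q$ be the size of $B$.

\emph{A rational number of large height.} Let $e$ and $\ell$ be integral cyclic
vectors for $B$ and its transpose. For $n$ a large prime, distinct eigenvalues of
$B$ have distinct $n$-th powers. As $B$ is invertible, $\Q[B^n]=\Q[B]$, and $e$,
$\ell$ are also cyclic for $B^n$. Hence
$$\ell\bigl((t-B^n)^{-1}e\bigr)=\frac{F(t)}{G(t)},\qquad G(t)=\det(t-B^n),$$
with $F,G\in\Z[t]$ coprime. Their resultant $\Delta$ is nonzero, and
$\log|\Delta|=O(n)$. Choose $L>q$, independent of $n$, with
$|\Delta|^{q/L}\leq\m(B)^{\eps n/2}$.

Let $t$ run over $2,\dots,L+1$, and let $W$ be the product of the positive
differences of these integers. Since $G$ is monic of degree $q$, Lagrange
interpolation shows that the greatest common divisor of any $q+1$ of the values
$G(t)$ divides $W$. So for each prime, at most $q$ of these values have larger
valuation than $W$. It follows that $\prod_t\gcd(\Delta,G(t))$ divides
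$W^L\Delta^q$. As $\gcd(F(t),G(t))$ divides $\Delta$, some $t$ satisfies
$$\gcd(F(t),G(t))\leq W\,\m(B)^{\eps n/2}.$$
Moreover $|G(t)|\geq2^{-q}\m(B)^n$ for large $n$. So the reduced denominator of
$F(t)/G(t)$ is at least $\m(B)^{(1-\eps)n}$ for large $n$.

Let $\rho$ be this fraction or its inverse, whichever has absolute value less
than~1. Its denominator $D$ is at least $\m(B)^{(1-\eps)n}$. The equations
$$x'=B^nx,\qquad tx-x'=ye,\qquad y'=\ell(x)$$
express the relation $y'=\rho^{\pm1}y$. Thus a multiplication by $\rho$ costs one
equation $x'=B^nx$ and a number of short equations bounded independently of $n$.

\emph{Division by $D^k$.} The numerator of $\rho$ is invertible modulo $D$. So we
can choose $c_k,c_{k-1},\dots,c_1\in\{0,\dots,D-1\}$ in turn, in such a way that
$D^{-k}-\sum_{j\geq i}c_j\rho^j\in D^{1-i}\Z$ for each $i$. This gives
$$D^{-k}=c_0+c_1\rho+\dots+c_k\rho^k,\qquad c_0\in\Z .$$
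Since $|\rho|\leq1-1/D$, we have $|c_0|\leq D^2$. Introduce variables $w_c=cx_+$
for all integers $|c|\leq D^2$. This takes $O(D^2)$ short equations,
independently of $k$. Finally impose
$$y_k=w_{c_k},\qquad y_j=\rho\,y_{j+1}+w_{c_j}\quad(0\leq j<k).$$
These equations use $k$ multiplications by $\rho$. They leave $x_+$ free and give
$y_0=D^{-k}x_+$. We take $x_-=y_0$.
\end{proof}

\section{Spectrum of hyperbolic manifolds}\label{fin}

\begin{proof}[Proof of Theorem~\ref{th2}]
Condition \eqref{simplex} is necessary by Proposition~\ref{budget}. For the
converse, note that the set of realizable limits is closed, by a diagonal
argument. So we may assume that $a_k>0$. After appending further numbers from
$(0,a_k]$ to the list of the $a_i$, we may also assume that \eqref{simplex} is an
equality. Put
$$\theta_j=a_j/4\quad(1\leq j\leq k),\qquad\theta_{k+1}=t/2,\qquad\theta_{k+2}=r,$$
so that $\sum\theta_j=\frac1{12\pi}$.

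Fix $R$ and $\eps$, and the data of Sections~\ref{glu} and~\ref{lin}. Choose a
large prime $n$, with in particular $C(C_1+1)\leq\eps nv$. Then let $V$ be large.
For each $j$ with $\theta_j>0$, take the system of Lemma~\ref{horner} with
$\lfloor6\pi\theta_jV/nv\rfloor$ long equations. Denote its distinguished indices
by $j-$ and $j+$, and its multiplier by $m_j$. By Proposition~\ref{fiber},
\begin{equation}\label{mj}
\log m_j\geq(1-\eps)^2\theta_jV-O(1)\qquad(V\to\infty).
\end{equation}
If $t$ or $r$ is zero, the corresponding system is omitted.

Apply Proposition~\ref{real} to the disjoint union of these systems. Take for $J$
the indices $j-$ for $j\leq k$, together with $(k+1)+$. For large $V$ we obtain a
manifold with
\begin{equation}\label{size}
\inj M\geq R/4,\qquad\vol M\leq(1+\eps)^2V .
\end{equation}
In each use of \eqref{alpha} below, $x$ and $\xi$ are supported on one of the
systems.

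\emph{Eigenvalues.} For $j\leq k$, take a solution with $x_{j-}=-m_j$ and
$x_{j+}=-m_j^2$. Let $\xi_{j+}=1$ be the only nonzero coordinate of $\xi$.
Condition \eqref{dual} reads $z_{j+}-m_jz_{j-}=0$, and it holds. So
$\beta_{j+}=\de\alpha_j$, where
$$\int_M\alpha_j\wedge\beta_{i+}=\pm m_j^2\,\delta_{ij}\qquad(i,j\leq k).$$
The forms $\beta_{i+}$ are exact, so these integrals do not change when
$\alpha_j$ is replaced by any other primitive. They are also orthogonal, of norm
at most $C$. It follows that every primitive $\alpha$ of a form $\beta$ in the
span of $\beta_{1+},\dots,\beta_{j+}$ satisfies
$\|\alpha\|\geq C^{-2}\min_{i\leq j}m_i^2\,\|\beta\|$. By the min-max principle,
\begin{equation}\label{eig}
\mu_j(M)\leq C^4\max_{i\leq j}m_i^{-4}.
\end{equation}

\emph{Torsion.} For $j=k+1$, take a solution with $x_{j+}=-1/m_j$ and
$x_{j-}=-1/m_j^2$, and let $\xi_{j-}=1$ be the only nonzero coordinate of $\xi$.
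Again \eqref{dual} holds. We get $\de\alpha=\beta_{j-}$ and
$\int_{\gamma_{j-}}\alpha=-1/m_j^2$. By construction $\beta_{j-}$ is the Thom
form of a knot parallel to $\gamma_{j-}$. As it is exact, $\gamma_{j-}$ has
finite order $N$ in $H_1(M;\Z)$. If $N\gamma_{j-}$ bounds the integral chain $c$,
then $-N/m_j^2=\int_c\beta_{j-}$ is an integer. Hence
\begin{equation}\label{tor}
\Tor M\text{ has an element of order at least }m_{k+1}^2 .
\end{equation}

\emph{Thurston norm.} Let $j=k+2$. Taking $\xi=0$ and a solution with
$x_{j-}\neq0$, we see that $\beta_{j-}$ is not exact. Taking $x=0$,
$\xi_{j+}=1$ and $\xi_{j-}=-m_j$, we see that $\beta_{j+}-m_j\beta_{j-}$ is
exact. So every family of integral classes spanning $H^1(M;\Q)$ contains a class
whose harmonic representative $\psi$ has
$\int\psi\wedge\beta_{j-}\in\Z\setminus\{0\}$. Then
$C\|\psi\|\geq|\int\psi\wedge\beta_{j+}|\geq m_j$. By \eqref{norms},
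\begin{equation}\label{thu}
\kappa(M)\geq m_{k+2}/(10\pi C).
\end{equation}

Now let $R\to\infty$ and $\eps\to0$, taking $V$ large enough at each stage. By
\eqref{mj}--\eqref{thu}, the lower limits of the normalized quantities in the
theorem are at least $a_i$, $t$ and $r$. The same holds with $|\Tor M|$ replaced
by the largest order of an element. Since \eqref{simplex} is an equality,
Proposition~\ref{budget} forces all these quantities to converge to the stated
limits.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
The first assertion follows from Proposition~\ref{budget} with $k=1$. For the
second, make the preceding construction with $k=1$, $a_1=\frac1{3\pi}$ and
$t=r=0$. For every large $V$, it gives a manifold satisfying \eqref{size} and
$$\log\mu_1(M)\leq-(1-\eps)^2\frac V{3\pi}+O(1).$$
Since $R$ and $\eps$ are arbitrary, the assertion follows.
\end{proof}

\end{document}
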